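\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Positively curved orbifolds with boundary]{Positively curved metrics\\ on orbifolds with boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact positively curved orbifold with boundary, of dimension at least three, is spherical, and that its space of positively curved metrics is weakly homotopy equivalent to its space of round metrics.
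\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine all compact positively curved Riemannian orbifolds with boundary in dimensions $n\geq3$, together with the homotopy type of the space of such metrics. Curvature means sectional curvature, and orbifolds are connected. The \emph{boundary} is the closure of the union of the strata of codimension one.

Such orbifolds arise as quotients of isometric actions and of singular Riemannian foliations. Gorodski and Lytchak met them in their search for new positively curved spaces among the quotients of spheres. They showed that the universal orbi-covering is always diffeomorphic to a sphere \cite[Theorem~1.5]{GL}, and asked whether the orbifold admits a metric of constant curvature \cite[Question~1.1]{GL}. The answer is affirmative.

\begin{thm}\label{first}
A compact positively curved Riemannian orbifold of dimension $n\geq3$ with non-empty boundary is diffeomorphic to $\bS^n/\Gamma$ for a finite group $\Gamma\subset\mathbf O(n+1)$.
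\end{thm}

Our main result says that the given metric can itself be made round without losing positivity, and that this can be done in families. Denote by $\cR^+(X)$ and $\cR^1(X)$ the spaces of metrics on $X$ of positive curvature and of constant curvature $1$, with the $C^\infty$ topology.

\begin{thm}\label{second}
Let $X$ be a compact orbifold of dimension at least $3$ with non-empty boundary. Then the inclusion $\cR^1(X)\to\cR^+(X)$ is a weak homotopy equivalence. If $\cR^+(X)$ is non-empty, then the moduli space $\cR^+(X)/\Diff(X)$ is path connected.
\end{thm}

In dimension three, statements of this kind come from the Ricci flow \cite{Ha}; see \cite{BK} for spaces of metrics. That method is not available in higher dimensions, where the flow does not preserve positive curvature \cite{BeKr}. In fact, both theorems are false without the boundary, since exotic spheres of positive curvature are now known to exist (see \cite{GG,GQTW} and the references therein). Thus a single reflection restores, in every dimension, the picture known in dimension three. Theorem~\ref{first} also fails in dimension two, because of the bad orbifolds pointed out in \cite{GL}.

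Both theorems follow from an equivariant statement on the universal orbi-covering. A \emph{reflection} is an involution whose fixed point set has a component of codimension one.

\begin{thm}\label{third}
Let a finite group $\Gamma$ containing a reflection act smoothly and effectively on a closed simply connected manifold $M$ of dimension $n\geq2$. Let $\cR^+$ and $\cR^1$ be the spaces of $\Gamma$-invariant metrics of positive curvature and of curvature $1$. Let $\mathcal K\subset\cR^+$ be compact, and let $\widehat{\mathcal K}$ be its saturation under the normalizer of $\Gamma$ in $\Diff(M)$. Then there is a homotopy $D_t:\widehat{\mathcal K}\to\cR^+$, $0\leq t\leq1$, such that
\[ D_0(g)=g,\qquad D_1(g)\in\cR^1,\qquad D_t(\varphi^*g)=\varphi^*D_t(g) \]
for all $g\in\widehat{\mathcal K}$ and all $\varphi$ in that normalizer.
\end{thm}

The last identity shows that no symmetry of the orbifold is lost along the way. In particular:

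\begin{cor}\label{linear}
Let $G$ be a compact group of isometries of a closed simply connected positively curved manifold. If $G$ normalizes a finite group of isometries containing a reflection, then the action of $G$ is smoothly equivalent to a linear action on a sphere.
\end{cor}

The closest earlier results are those of Fang, Grove and Thorbergsson \cite[Theorem~2.10]{FGT} and of Fang and Grove \cite{FG}, which identify the actions of groups \emph{generated} by reflections. They rest on the convexity arguments that Wilking used to describe orbit spaces as joins \cite{Wi}. For Theorem~\ref{first} one has to control, in addition, the symmetries which permute the walls of a chamber. Theorem~\ref{second} appears to be new even for a group of order two. For the hemisphere it identifies the space of positively curved metrics with a pseudoisotopy space (Remark~\ref{hemi}).

The obvious approach would be to shrink a chamber towards its soul. This changes the dihedral angles, and one would have to smooth corners of all codimensions. We avoid singular metrics altogether. From the distances to the walls we build a smooth equivariant map $\Phi$ from $M$ to the reflection representation $E$, whose graph is positively curved for every scaling of $E$. We then move the graph through positively curved submanifolds of warped products on $M\times E$, until it shrinks to a point as the level sets of a Morse function do near a maximum.

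Several ingredients are classical. We use the concavity of the distance to the boundary, due to Cheeger--Gromoll and Perelman, and the smoothing of Greene and Wu \cite{GW}. The use of concave functions with obtuse gradients goes back to Perelman \cite{Per}. The map $\Phi$ has only definite folds, like the special generic maps of \cite{BdR}. Small fibers with concave radius also occur in the recent constructions on exotic spheres, cf.~\cite{GQTW}.

The paper is organized as follows. Section~\ref{prel} fixes the notation. In Section~\ref{lip} we study a Lipschitz version of $\Phi$, and in Section~\ref{smooth} we smooth it. The delicate point there is that the Hessian of the smoothing is unbounded, so that small errors of the wrong sign cannot simply be ignored. The outcome is Proposition~\ref{key}, on which the rest of the proof is based. In Section~\ref{main} we construct the family of submanifolds, and in Section~\ref{concl} we deduce the theorems.

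\section{Preliminaries}\label{prel}

Until Section~\ref{concl}, $M$ and $\Gamma$ are as in Theorem~\ref{third} and $g\in\mathcal K$. We write $R(u,u')=\la R(u,u')u',u\ra$. The constants implicit in $O(\cdot)$, and the positive constants called $c$, are uniform on $\mathcal K$. So are all statements proved by compactness: one lets the metric converge along with the other data.

\subsection{Reflection groups}\label{refl}
We refer to \cite[Chapter~10]{Da} and \cite{AKLM} for the following facts. The fixed point set of a reflection is a totally geodesic hypersurface, called a \emph{wall}, which divides $M$ into two half-spaces. The normal subgroup $W\subset\Gamma$ generated by the reflections is a Coxeter group and acts simply transitively on the chambers. Fix a closed chamber $C$ with walls $Z_1,\dots,Z_k$ and reflections $s_1,\dots,s_k$. Then $\Gamma=W\rtimes\Gamma_C$, where $\Gamma_C$ is the stabilizer of $C$.

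Let $m_{ij}$ be the order of $s_is_j$ and $c_{ij}=-\cos(\pi/m_{ij})$. The \emph{reflection representation} $E$ is the Euclidean space with a basis of simple roots $\alpha_1,\dots,\alpha_k$, where $\la\alpha_i,\alpha_j\ra=c_{ij}$. The group $\Gamma$ acts on $E$, with $\Gamma_C$ permuting the simple roots. We denote by $\omega_1,\dots,\omega_k$ the dual basis and by $E^+$ the closed cone it spans, and we put $\rho=\sum\omega_i$. A \emph{block} is the set of vertices of a connected component of the Coxeter graph.

Each root $\alpha$ determines a wall $Z_\alpha$ and a closed half-space $M_\alpha$. We have $wC\subset M_\alpha$ if and only if $w^{-1}\alpha$ is a positive root. Let $d_\alpha$ be the signed distance to $Z_\alpha$, non-negative on $M_\alpha$, and let $n_\alpha$ be its gradient along $Z_\alpha$. For $\alpha=\alpha_i$ we write $M_i$, $d_i$, $n_i$. Along $Z_i\cap Z_j$ we have $\la n_i,n_j\ra=c_{ij}$.

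For $I\subset\{1,\dots,k\}$, let $W_I$ be generated by the $s_i$ with $i\in I$, and let $B_I=\bigcap_{i\in I}Z_i$. The stabilizer of $x\in C$ in $W$ is $W_I$ with $I=\{i:d_i(x)=0\}$. The $\eps$-ball around $x\in C$ lies in $W_I\cdot C$ with $I=\{i:d_i(x)\leq\eps\}$. The walls $Z_i$, $i\in I$, meet transversally. Hence, if $\sum_{i\in I}|d_i|$ is small, it is comparable to the distance to $B_I$.

We rescale the metrics in $\mathcal K$ by a common constant, so that
\begin{equation}\label{norm}
\sec\geq m^2,\qquad \operatorname{diam}M\leq\pi/m,\qquad\text{where } m=\max\{2,m_{ij}\}.
\end{equation}

\subsection{Concavity and smoothing}\label{moll}
We call a Lipschitz function $f$ \emph{sine-concave} on a set if $f''+f\leq0$, in the sense of distributions, along all unit speed geodesics in the set. Since $\sec\geq1$, the function $\sin d_\alpha$ is sine-concave on $M_\alpha$; see \cite[Theorem~3.3.1]{Pet}.

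Fix a smooth radial probability density $\chi$ supported in the unit ball of $\R^n$. Following \cite{GW}, set
\[ f^\eps(x)=\int_{T_xM}f(\exp_x\eps\xi)\,\chi(\xi)\,d\xi . \]
This is a smooth function, and the operation commutes with isometries. Let $f$ be Lipschitz and let $B$ be the closed $\eps$-ball around $x$. We will use the following standard properties.
\begin{itemize}
\item $f^\eps=f+O(\eps)$. If $f$ is smooth, this holds in $C^2$.
\item Up to $O(\eps)$, the vector $\nabla f^\eps(x)$ is an average of parallel translates of $\nabla f$ over $B$.
\item $|\Hess f^\eps(x)|$ is bounded by a constant times each of $\eps^{-2}\sup_B|f|$ and $\eps^{-1}\sup_B|\nabla f|$.
\item If $f$ is sine-concave near $B$, then $\Hess f^\eps(x)\leq(-f(x)+O(\eps))g$.
\end{itemize}
The last property holds because, for a parallel field $\xi$ along a geodesic, the curve $\exp(\eps\xi)$ has speed $1+O(\eps)$ and acceleration $O(\eps)$.

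\subsection{Level sets}
For an $E$-valued symmetric bilinear form $A$ and a symmetric operator $L$ on $E$, write
\[ L[A](u,u')=\la LA(u,u),A(u',u')\ra-\la LA(u,u'),A(u,u')\ra . \]
Let $0$ be a regular value of an $E$-valued map $F$ on a Riemannian manifold. By the Gauss equation, the curvature of $F^{-1}(0)$ is the ambient curvature plus
\begin{equation}\label{gauss}
(dF\,dF^*)^{-1}[\Hess F].
\end{equation}

\subsection{Linear algebra}\label{linalg}
If $A_1,A_2$ are positive semidefinite scalar forms, then
\[ A_1(u,u)A_2(u',u')+A_2(u,u)A_1(u',u')-2A_1(u,u')A_2(u,u')\geq0 . \]
If a positive definite matrix has non-positive off-diagonal entries, then all entries of its inverse are non-negative. If a positive semidefinite matrix has negative off-diagonal entries, then its kernel is zero or is spanned by a vector with positive entries. See \cite[Chapter~6]{BP} for the last two facts.

\section{Distances to the walls}\label{lip}

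Put $f_i=\sin d_i$. Define a $\Gamma$-equivariant Lipschitz map $\Phi_0:M\to E$ by
\[ \Phi_0(wx)=w\sum_if_i(x)\,\omega_i,\qquad x\in C,\ w\in W . \]
On the unit sphere in a linear representation, $\Phi_0$ is the orthogonal projection onto the span of the roots. There one has $\la\nabla f_i,\nabla f_j\ra+f_if_j=c_{ij}$. We begin with the corresponding inequality on $M$.

A \emph{direction from $Z_i$} at $x\in M_i$ is the terminal velocity $u_i$ of a unit speed shortest geodesic from $Z_i$ to $x$. For $x\in Z_i$ it is $n_i$. The vector $\xi_i=\cos d_i(x)\,u_i$ is a supergradient of $f_i$ on $M_i$.

\begin{lem}\label{angle}
Let $i\neq j$ and $x\in Q=M_i\cap M_j$. Let $u_i$, $u_j$ be directions from $Z_i$, $Z_j$ at $x$ whose geodesics lie in $Q$. Then
\[ \la\xi_i,\xi_j\ra+f_i(x)f_j(x)\leq c_{ij}. \]
Such directions exist at every point of $Q$. At interior points, all directions from $Z_i$ and $Z_j$ are of this kind.
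\end{lem}

\begin{proof}
Let $x$ be an interior point. A shortest geodesic from $x$ to $Z_i$ extends to a shortest geodesic from $x$ to $s_ix\in M_j$. If it left $M_j$, then reflecting the outer part would give a shortest path with a corner. This proves the last assertion, and existence follows by taking limits.

The triples $(x,u_i,u_j)$ in the statement form a compact set. Denote the left hand side of the inequality by $\theta$. Among the triples maximizing $\theta$, choose one with the least value of $d_i+d_j$. If this value is zero, then $\theta=c_{ij}$.

Otherwise, say $d=d_i(x)>0$. Let $\gamma:[0,d]\to Q$ be the geodesic of $u_i$, with $p=\gamma(0)$, and let $y=f_j\circ\gamma$. The function $y\sin t+y'\cos t$ has derivative $(y''+y)\cos t\leq0$. By the first variation inequality, its value at $d-$ is at least $\theta(x,u_i,u_j)$. Its value at $0+$ is at most $\theta(p,n_i,u_j')$, for any direction $u_j'$ from $Z_j$ at $p$ as in the statement. So $(p,n_i,u_j')$ is a maximizer too. Since $\ell:=d_j(p)\leq d_i(x)+d_j(x)$, equality holds here, and $\ell>0$.

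Repeat the argument with this triple and with $i,j$ exchanged. We find that the initial point $p'\in Z_j$ of the geodesic of $u_j'$ satisfies $d_i(p')=\ell$. Therefore this geodesic meets $Z_i$ orthogonally, that is, $u_j'=-n_i$. By \eqref{norm}, the maximum of $\theta$ is $-\cos\ell\leq c_{ij}$.
\end{proof}

In particular, at interior points of $C$ all shortest geodesics to the walls $Z_i$ lie in $C$. At the other points of $C$, some of them do.

\begin{lem}\label{conc}
For each root $\alpha$, the function $\la\alpha,\Phi_0\ra$ is sine-concave on the interior of $M_\alpha$.
\end{lem}

\begin{proof}
By continuity, it suffices to consider geodesics which cross the walls transversally and one at a time. By equivariance we may work near $C$, with $\alpha=\sum a_i\alpha_i$ and $a_i\geq0$. On $C$ the function is $f=\sum a_if_i$, which is sine-concave.

Suppose that the geodesic enters $C$ through $Z_j$ at $x$, with velocity $z+bn_j$, where $z\in T_xZ_j$ and $b>0$. On $C$ we have $\la\alpha,\Phi_0\circ s_j\ra=f-2\la\alpha,\alpha_j\ra f_j$. So the right derivative minus the left derivative equals
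\[ Df(z+bn_j)+Df(-z+bn_j)-2b\la\alpha,\alpha_j\ra
\leq2b\sum_ia_i\bigl(\la\xi_i,n_j\ra-c_{ij}\bigr). \]
Here $Df$ is the one-sided derivative, and the $\xi_i$ come from geodesics in $C$. The last sum is non-positive by Lemma~\ref{angle}.
\end{proof}

\begin{lem}\label{cubic}
Let $i\in I$ and $e_i=\la\alpha_i,\Phi_0\ra-f_i$. For $w\in W_I$, the restriction of $e_i$ to $wC$ agrees near $B_I$ with a smooth function whose $2$-jet vanishes along $B_I$. If $I$ is a block, this holds for all $w\in W$.
\end{lem}

\begin{proof}
Write $\alpha_i=\sum_{l\in I}a_l\,w\alpha_l$. On $wC$ we have $e_i=\sum a_l\sin d_{w\alpha_l}-\sin d_i$. Every term vanishes along $B_I$, and so does its Hessian, because the walls are totally geodesic. The gradient along $B_I$ is $\sum a_ln_{w\alpha_l}-n_i=0$. If $I$ is a block, then $e_i$ is invariant under the reflections of the other blocks.
\end{proof}

\section{A map with positively curved graph}\label{smooth}

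\subsection{Estimates for the smoothing}
Let $\Phi=\Phi_0^\eps$ and $\phi_i=\la\alpha_i,\Phi\ra$. The map $\Phi$ is smooth and $\Gamma$-equivariant. All estimates below are at points of $C$. We put
\[ r_i=\sum_{l\in I}f_l,\qquad\text{where $I$ is the block containing $i$.} \]
When $r_i$ is small, it is comparable to the distance to $B_I$. Lemma~\ref{cubic} then gives
\begin{equation}\label{grad}
\nabla\phi_i=\nabla d_i+O(r_i^2+\eps).
\end{equation}

\begin{lem}\label{hess}
We have $-\Hess\phi_i\geq(f_i-O(\eps))g$ and $|\Hess\phi_i|=O(1+r_i^2/\eps)$.
\end{lem}

\begin{proof}
If $d_i(x)>\eps$, the first claim follows from Lemma~\ref{conc} and Subsection~\ref{moll}. Otherwise, apply Lemma~\ref{cubic} with $I=\{l:d_l(x)\leq\eps\}$. It gives $e_i=O(\eps^3)$ on the $\eps$-ball around $x$, so $\Hess e_i^\eps(x)=O(\eps)$. Moreover $\Hess f_i(x)=O(\eps)$ and $f_i(x)\leq\eps$. This proves the first claim.

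If $r_i$ is small, the second claim follows from $|\nabla e_i|=O((r_i+\eps)^2)$ on the ball. Otherwise it follows from the Lipschitz bound for $\Phi_0$.
\end{proof}

Let $i\neq j$. The function $\phi_j-c_{ij}\phi_i$ is $s_i$-invariant, so its normal derivative vanishes along $Z_i$. Since $c_{ij}\leq0$, its Hessian on $C$ is at most $(-f_j+O(\eps))g$. If $x\in C$ is close to $Z_i$, the normal geodesic from $Z_i$ to $x$ lies in $C$. Integrating along it, we get
\begin{equation}\label{normal}
\la\nabla\phi_j-c_{ij}\nabla\phi_i,\nabla d_i\ra\leq-f_if_j+O(d_i^2+d_i\eps).
\end{equation}

\begin{lem}\label{gram}
For all $i,j$, including $i=j$, we have
\[ \la\nabla\phi_i,\nabla\phi_j\ra\leq c_{ij}-f_if_j+o(1) \]
as $\eps\to0$, uniformly on $C$.
\end{lem}

\begin{proof}
Let $x_\eps\to x\in C$ along a sequence $\eps\to0$, and let $W_I$ be the stabilizer of $x$. If $i\in I$, then $\nabla\phi_i(x_\eps)\to n_i$ by Lemma~\ref{cubic}. In this case the inequality holds in the limit, trivially for $j=i$ and by \eqref{normal} for $j\neq i$.

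Assume now that $i,j\notin I$. Identify the span of the $\alpha_l$, $l\in I$, with the normal space of $B_I$ at $x$, via $\alpha_l\mapsto n_l$. Let $p_i$ be the orthogonal projection of $\alpha_i$ to this space. By equivariance, the limits at $x$ of gradients of $\la\alpha_i,\Phi_0\ra$ have the form
\[ p_i+w(\xi_i-p_i),\qquad w\in W_I, \]
where $\xi_i$ comes from a shortest geodesic in $C$. Every limit of $\nabla\phi_i(x_\eps)$ lies in the convex hull of these vectors.

For $l\in I$ we have $\la p_i,n_l\ra=c_{il}\leq0$. Lemma~\ref{angle} gives $\la\xi_i-p_i,n_l\ra\leq0$. Thus $p_i$, $\xi_i-p_i$ and the corresponding vectors for $j$ all lie in one closed chamber of $W_I$ in $T_xM$. Vectors $a,a'$ in one chamber satisfy $\la wa,w'a'\ra\leq\la a,a'\ra$. Hence
\[ \la p_i+w(\xi_i-p_i),\,p_j+w'(\xi_j-p_j)\ra\leq\la\xi_i,\xi_j\ra\leq c_{ij}-f_if_j . \]
The last step is Lemma~\ref{angle} if $i\neq j$, and the Cauchy--Schwarz inequality if $i=j$.
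\end{proof}

For indices in different blocks we need a sharper bound.

\begin{lem}\label{cross}
Let $i,j$ lie in different blocks. For each $\eta>0$ and all sufficiently small $\eps$,
\[ \la\nabla\phi_i,\nabla\phi_j\ra\leq-f_if_j+\eta\,r_ir_j+O(\eps). \]
\end{lem}

\begin{proof}
We may assume $r_i\leq r_j$. Let $\theta>0$ be small in terms of $\eta$.

If $r_i\leq\theta r_j$, then \eqref{grad} and \eqref{normal} bound the left hand side by $-f_if_j+O(r_i^2+\eps)$. This suffices.

Suppose next that $\theta r_j\leq r_i$ and $r_j\leq\theta^2$. Let $I$ be the block of $i$. The function $f_j$ is smooth near $x$ and $W_I$-invariant, so $\nabla f_j$ is tangent to $B_I$. By Lemma~\ref{cubic}, on the $\eps$-ball around $x$,
\[ \la\nabla e_i,\nabla f_j\ra=O((r_i+\eps)^3),\qquad|\nabla e_i|=O((r_i+\eps)^2). \]
The same holds with $i$ and $j$ exchanged. Using Lemma~\ref{angle}, we obtain
\[ \la\nabla\phi_i,\nabla\phi_j\ra=\la\nabla f_i,\nabla f_j\ra+O(r_j^3+\eps)\leq-f_if_j+O(\theta r_ir_j+\eps). \]

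In the remaining case $r_ir_j\geq\theta^5$, and Lemma~\ref{gram} applies.
\end{proof}

\subsection{The curvature of the graph}
Set
\[ A=-\Hess\Phi,\qquad P=d\Phi\,d\Phi^*:E\to E . \]
We call $x$ \emph{regular} if $d\Phi_x$ is surjective, and \emph{critical} otherwise. At regular points we put $T(u)=P^{-1}A(u,u)$.

\begin{prop}\label{key}
For all sufficiently small $\eps$, the following hold at every $x\in M$.
\begin{enumerate}
\item[(a)] If $\mu\geq0$ and $P+\mu$ is invertible, then $R+(P+\mu)^{-1}[A]$ is positive on all planes.
\item[(b)] If $x$ is critical, then $\ker P$ is a line. It contains a unit vector $\nu_x$ such that $\la\nu_x,A\ra$ is positive definite.
\item[(c)] If $x$ is regular, then $|u|^2+\la T(u),\Phi(x)\ra>0$ for all $u\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
By equivariance we may assume $x\in C$. We first pass to a basis of $E$ in which the inequalities within a block become strict. Let $\delta(i,l)$ be the distance in the Coxeter graph, and put
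\[ \beta_i=\sum_l\theta^{\delta(i,l)}\alpha_l , \]
where $l$ runs through the block of $i$. For $i\neq j$ in the same block, the lowest power of $\theta$ in $\la\beta_i,\beta_j\ra$ is $\theta^{\delta(i,j)-1}$, and its coefficient is negative. Fix $\theta>0$ so small that the $\beta_i$ form a basis and all these products are negative.

Write $\psi_i=\la\beta_i,\Phi\ra$, $A_i=\la\beta_i,A\ra$ and $G_{ij}=\la(P+\mu)\beta_i,\beta_j\ra$. We apply Lemmas~\ref{hess}, \ref{gram} and~\ref{cross}, the last with a fixed small $\eta$. For small $\eps$ and all $\mu\geq0$ they give
\begin{gather}
\psi_i\geq cr_i-O(\eps),\quad A_i\geq(cr_i-O(\eps))g,\quad|A_i|=O(1+r_i^2/\eps),\label{E1}\\
G_{ij}\leq-c\quad\text{for $i\neq j$ in the same block},\label{E2}\\
G_{ij}\leq-cr_ir_j+O(\eps)\quad\text{for $i,j$ in different blocks}.\label{E3}
\end{gather}
The entries in \eqref{E3} are bounded and do not depend on $\mu$.

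Let $\Lambda$ be a large constant, to be fixed below. Call $i$ \emph{small} if $r_i\leq\Lambda\sqrt\eps$, and \emph{large} otherwise. This depends only on the block of $i$. We use the subscripts $S$ and $L$ for the two sets of indices, either of which may be empty. We write $O_\Lambda$ when the implicit constant may depend on $\Lambda$, and we take $\eps$ small in terms of $\Lambda$.

For small $i$ we have $|A_i|=O_\Lambda(1)$. By \eqref{grad} and compactness, the Gram matrix of the $\nabla\phi_i$ with small $i$ is close to $(c_{ij})$. So $G_{SS}\geq c\cdot\id$. Its off-diagonal entries are at most $O(\eps)$, so it differs by $O(\eps)$ from a positive definite matrix with non-positive off-diagonal entries. By Subsection~\ref{linalg}, $G_{SS}^{-1}$ is bounded and its entries are at least $-O(\eps)$. The same is then true of
\[ U=-G_{LS}G_{SS}^{-1}. \]

The Schur complement $H=G_{LL}+UG_{SL}$ is positive semidefinite. Its off-diagonal entries are at most $-c\Lambda^2\eps+O(\eps)$. We fix $\Lambda$ so that they are negative. For large $j$, \eqref{E1} shows that
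\[ \hat A_j=A_j+\sum_{i\in S}U_{ji}A_i\geq\bigl(c\Lambda\sqrt\eps-O_\Lambda(\eps)\bigr)g>0 . \]
In the same way, $\hat\psi_j=\psi_j+\sum_{i\in S}U_{ji}\psi_i>0$.

Suppose that $G$ is invertible. For $a,a'\in E$ with components $a_i=\la\beta_i,a\ra$ and $a_i'=\la\beta_i,a'\ra$, we have
\[ \la(P+\mu)^{-1}a,a'\ra=a_S^tG_{SS}^{-1}a_S'+(a_L+Ua_S)^tH^{-1}(a_L'+Ua_S'). \]
All entries of $H^{-1}$ are non-negative, and the $\hat A_j$ are positive definite. So the second term contributes non-negatively to $(P+\mu)^{-1}[A]$. The first term involves only bounded quantities, and these have the right sign up to $O(\eps)$. Hence
\[ (P+\mu)^{-1}[A](u,u')\geq-O_\Lambda(\eps)|u\wedge u'|^2 . \]
Likewise, $\la T(u),\Phi\ra\geq-O_\Lambda(\eps)|u|^2$ at regular points. This proves (a) and (c).

Finally, let $\mu=0$ and let $G$ be singular. Then $\ker H$ is spanned by a vector $\nu_L$ with positive entries. The kernel of $P$ is spanned by $\nu=\sum\nu_i\beta_i$, where $\nu_S=U^t\nu_L$. Thus $\la\nu,A\ra=\sum_{j\in L}\nu_j\hat A_j>0$, which proves (b).
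\end{proof}

From now on $\eps$ is fixed. Let $\Delta\subset E$ be the convex hull of $\Phi(M)$.

\begin{cor}\label{tight}
The map $\Phi$ has the following properties.
\begin{enumerate}
\item[(a)] For $\nu\neq0$, the function $\la\nu,\Phi\ra$ has exactly two critical points, both non-degenerate. The origin is an interior point of $\Delta$. If $x$ is critical, then $\la\nu_x,\Phi\ra$ is maximal at $x$, so that $\Phi(x)\in\partial\Delta$.
\item[(b)] We have $\Phi^{-1}(E^+)=C$. The points $x$ and $\Phi(x)$ have the same stabilizer in $W$.
\item[(c)] There is $b>0$ such that $\la\nu_x,\Phi(x)\ra\geq b$ at all critical points, and
\[ |u|^2+\la T(u),\Phi(x)\ra\geq b\,|T(u)| \]
at all regular points.
\end{enumerate}
\end{cor}

\begin{proof}
By Proposition~\ref{key}(b), every critical point of $\la\nu,\Phi\ra$ is a non-degenerate local extremum. Since $M$ is connected and $n\geq2$, there is exactly one of each kind. The function has mean zero, because $W$ fixes no non-zero vector of $E$. So its maximum is positive. This proves (a).

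For a root $\alpha$, the function $\la\alpha,\Phi\ra$ vanishes on $Z_\alpha$ and has exactly one critical point on each side. Hence it does not vanish off $Z_\alpha$. It is positive inside $M_\alpha$, as $\Phi$ is close to $\Phi_0$. This proves (b).

The first inequality in (c) follows from (a) by compactness. Let regular points converge to a critical point $x$, and let $|u|=1$. Then Proposition~\ref{key}(b) shows that $|T(u)|\to\infty$ and $T(u)/|T(u)|\to\nu_x$, uniformly in $u$. This gives the second inequality near the critical set. Elsewhere it follows from Proposition~\ref{key}(c) and compactness.
\end{proof}

\section{Main step}\label{main}

For $\tau\geq0$ and a smooth map $\Xi:E\to E$, put
\[ h(v)=1-\tau|v|^2,\qquad F(x,v)=\Xi(v)-h(v)\Phi(x), \]
and
\[ N(\tau,\Xi)=\{(x,v)\in M\times E:\ h(v)\geq0,\ F(x,v)=0\}. \]
Thus $N(0,\id)$ is the graph of $\Phi$. We are going to join it to a point through manifolds of this form.

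\subsection{Folding the representation}
For $v\in E$, let $v^+$ be the point of its $W$-orbit in $E^+$. Fix a small $\sigma>0$. Let $\Theta^+:E\to E^+$ be the convolution of
\[ v\longmapsto\sum_i\max\{\la\alpha_i,v^+\ra-\sigma,\,0\}\,\omega_i \]
with a radial kernel of radius $\sigma/2$. This map is smooth, $W$-invariant and $\Gamma_C$-equivariant. If $v\in E^+$ and $\la\alpha_i,v\ra=0$, then $\la\alpha_i,\Theta^+\ra$ vanishes near $v$. So near any $v\in E^+$, the values of $\Theta^+$ are fixed by the stabilizer of $v$ in $W$. It follows that
\[ \Theta^1(wv)=w\Theta^+(v),\qquad v\in E^+,\ w\in W, \]
defines a smooth $\Gamma$-equivariant map, which coincides with $\Theta^+$ near $E^+$. We take $\sigma$ so small that $|\Theta^1-\id|<1$.

\subsection{The family}\label{family}
Let $\tau_0$ be large and $\delta=\tau_0^{-1/2}$. Let $s_*>0$ be determined by $s_*\rho\in\partial\Delta$. We may assume $\delta<s_*$. The family consists of four pieces.
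\begin{enumerate}
\item $\Xi=\id$ and $0\leq\tau\leq\tau_0$.
\item $\tau=\tau_0$ and $\Xi(v)=\delta\,\Theta(v/\delta)$, where $\Theta=(1-s)\id+s\Theta^1$ and $0\leq s\leq1$.
\item The same, with $\Theta=(1-s)\Theta^++s\rho$.
\item $\tau=\tau_0$ and $\Xi$ is the constant $s\rho$, where $\delta\leq s\leq s_*$.
\end{enumerate}
Write $\gamma\in\Gamma$ as $\gamma=w\gamma_C$, with $w\in W$ and $\gamma_C\in\Gamma_C$. In (1) and (2) it acts by $(x,v)\mapsto(\gamma x,\gamma v)$. In (3) and (4) it acts by $(x,v)\mapsto(\gamma_Cx,\gamma v)$.

In all cases, $\Xi$ has no zeros on the sphere $\{h=0\}$. So the sets $N(\tau,\Xi)$ lie in $\{h>0\}$, and the union of the sets in each piece is compact. On $\{h\geq0\}$, the Hessian of $\Xi$ is zero in (1) and (4), and is $O(\sqrt{\tau_0})$ in (2) and (3). So we can choose $\tau_0$ such that, throughout,
\begin{equation}\label{small}
|\Hess\Xi(e,e)|\leq b\,\tau|e|^2 .
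\end{equation}

The last member of the family is a point. Indeed, $s_*\rho/h(v)\in\Delta$ forces $v=0$. Moreover, by Corollary~\ref{tight}(a), exactly one point $x_*\in M$ is mapped to $s_*\rho$. This point is critical.

\begin{lem}\label{trans}
For large $\tau_0$, the differential $dF$ is surjective along every member of the family except the last one.
\end{lem}

\begin{proof}
We need only consider points $(x,v)$ where $x$ is critical. There it suffices to show that $\nu_x$ is not orthogonal to
\[ dF(0,v)=d\Xi(v)+2\tau|v|^2\Phi(x). \]
In (1) this vector equals $(h+2\tau|v|^2)\Phi(x)$, and $\la\nu_x,\Phi(x)\ra>0$. In (2) and (3) we have $bh\leq|\Xi|=O(\delta)$ and $d\Xi(v)=O(\delta)$. So the inner product with $\nu_x$ is at least $2b-O(\delta)$. In (4) it vanishes only if $v=0$. But then $s\rho=\Phi(x)\in\partial\Delta$, so $s=s_*$.
\end{proof}

Let $g_\kappa=(1+\kappa|v|^2/4)^{-2}|dv|^2$, a metric of constant curvature $\kappa$ on $E$. We give $N(\tau,\Xi)$ the metric induced by the warped product
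\begin{equation}\label{warp}
\lambda^2h(v)^2g+g_\kappa .
\end{equation}

\begin{lem}\label{fold}
The last member of \textup{(2)} is equivariantly isometric to the first member of \textup{(3)}.
\end{lem}

\begin{proof}
For $v\in wE^+$, send $(x,v)$ to $(w^{-1}x,v)$. Every element of $W$ that fixes $v$ also fixes $\Phi(x)=\Xi(v)/h(v)$, and hence fixes $x$ by Corollary~\ref{tight}(b). So the map is well defined. It is an equivariant bijection. Near a point with $v\in E^+$, the two submanifolds coincide and the map is the identity. By equivariance it is an isometry.
\end{proof}

\subsection{Curvature}

\begin{prop}\label{curv}
There are $\kappa,\lambda>0$ such that every member of the family, except the last one, is positively curved. The graph $N(0,\id)$ remains positively curved if $\kappa$ is replaced by any number in $[0,\kappa]$.
\end{prop}

\begin{proof}
We compute the Hessian of $h\Phi$ in the metric \eqref{warp}. The term $dh\otimes d\Phi+d\Phi\otimes dh$ from the product rule cancels against the Christoffel symbols of the warped product. Thus
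\[ \Hess F=\mathcal A+O(\kappa+\lambda^2),\qquad\mathcal A=hA+2\tau\,\Phi\,|dv|^2+\Hess\Xi, \]
where $\Hess\Xi$ is the Euclidean Hessian. Moreover,
\[ dF\,dF^*=\lambda^{-2}(P+\lambda^2P'), \]
where $P'\geq0$ is the bounded operator formed from the derivatives of $F$ in the directions of $E$.

Let $z=(u,e)$ and $z'=(u',e')$ lie in $\ker dF$. By \eqref{gauss} and the curvature formula for warped products, the curvature of $N(\tau,\Xi)$ on $z\wedge z'$ is
\begin{equation}\label{total}
\kappa\,|e\wedge e'|_{g_\kappa}^2+\lambda^2\mathcal B,
\end{equation}
where
\begin{align*}
\mathcal B={}&h^2R(u,u')+2\tau h\,|u\otimes e'-u'\otimes e|^2\\
&+(P+\lambda^2P')^{-1}[\Hess F](z,z')+O(\kappa+\lambda^2).
\end{align*}
We take $z,z'$ orthonormal for the fixed metric $g+|dv|^2$. The data consisting of a parameter of the family, a point $(x,v)$ and such a pair form a compact set. Here we include the last member of the family.

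First let $x$ be critical. Then $\la\nu_x,\mathcal A\ra$ is positive definite on $\ker dF$. For $\tau>0$ this follows from Proposition~\ref{key}(b), Corollary~\ref{tight}(c) and \eqref{small}. For $\tau=0$ it holds because $e=d\Phi(u)$. For nearby data and small $\lambda$, the operator $P+\lambda^2P'$ has exactly one small eigenvalue $p$, with a unit eigenvector $\nu$ close to $\nu_x$. By Lemma~\ref{trans}, $p>0$ except at the last member. The inverse operator is $p^{-1}\nu\otimes\nu$ plus a bounded operator. Therefore $\mathcal B>0$ on a fixed neighborhood of the data with $x$ critical, for all small $\kappa\geq0$ and $\lambda>0$.

On the compact complement of this neighborhood, $\mathcal B$ extends continuously to $\kappa=\lambda=0$. Call the limit $\mathcal B_0$. We claim that $\mathcal B_0>0$ whenever $e\wedge e'=0$. After a rotation of the pair, we may assume $e=0$. Then $u\neq0$ and $d\Phi(u)=0$, and
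\begin{align*}
\mathcal B_0={}&h^2\bigl(R+P^{-1}[A]\bigr)(u,u')\\
&+2\tau h|e'|^2\bigl(|u|^2+\la T(u),\Phi\ra\bigr)+h\la T(u),\Hess\Xi(e',e')\ra .
\end{align*}
By Corollary~\ref{tight}(c) and \eqref{small}, the second line is at least
\[ \tau h|e'|^2\bigl(|u|^2+\la T(u),\Phi\ra\bigr)\geq0 . \]
If $u$ and $u'$ are linearly independent, the first line is positive by Proposition~\ref{key}(a). Otherwise the first line vanishes and $e'\neq0$. This cannot happen on the graph of $\Phi$, so $\tau>0$. The second line is then positive by Proposition~\ref{key}(c). The claim follows.

By compactness, there is $c>0$ such that $\mathcal B>0$ whenever $|e\wedge e'|\leq c$ and $\kappa,\lambda$ are small. Fix such a $\kappa>0$. On the remaining data $\mathcal B$ is bounded below, so \eqref{total} is positive once $\lambda$ is small enough.

Finally, on the graph of $\Phi$ we have $\mathcal B_0=R+P^{-1}[A]$, which is positive on all planes. So there $\mathcal B>0$ for all small $\kappa\geq0$ and $\lambda>0$. This gives the last assertion.
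\end{proof}

\subsection{The end of the family}\label{end}
Since $\la\nu_{x_*},\rho\ra>0$, the map $\Phi$ is transverse to the ray $\R_{>0}\,\rho$ at $x_*$. So near $x_*$ the preimage $Y$ of this ray is a submanifold of dimension $n-k+1$. Write $\Phi=y\rho$ on $Y$. The function $y$ is a positive multiple of $\la\nu_{x_*},\Phi\ra|_Y$, so it has a non-degenerate maximum at $x_*$.

For $s$ close to $s_*$, the manifolds in (4) are the level sets
\[ \{(x,v)\in Y\times E:\ y(x)h(v)=s\}. \]
The manifold $Y\times E$ has dimension $n+1$. The function $yh$ has a non-degenerate maximum at the point $(x_*,0)$, which is fixed by $\Gamma$.

Use normal coordinates at this point for the metric induced by \eqref{warp}, and rescale by $r^{-1}$, where $r=\sqrt{s_*-s}$. The rescaled level sets are radial graphs over the unit sphere of $T_{x_*}Y\oplus E$. They and their rescaled metrics depend smoothly on $r$, up to and including $r=0$. At $r=0$ we get a $\Gamma$-invariant ellipsoid in Euclidean space. Interpolating linearly between its quadratic form and the Euclidean one joins it to the unit sphere through invariant ellipsoids. All these hypersurfaces are positively curved.

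\section{Conclusion}\label{concl}

\begin{proof}[Proof of Theorem~\ref{third}]
After the rescaling \eqref{norm}, follow the path
\[ g+t\,\Phi^*|dv|^2,\qquad0\leq t\leq\lambda^{-2}. \]
For $t>0$, \eqref{gauss} shows that its curvature is $R+(P+t^{-1})^{-1}[A]$. This is positive by Proposition~\ref{key}(a). Scaling by $\lambda^2$, we reach the graph of $\Phi$ with the metric \eqref{warp} for $\kappa=0$.

Now raise $\kappa$ to the value in Proposition~\ref{curv}. Then follow the family of Subsection~\ref{family}, passing from (2) to (3) by Lemma~\ref{fold}. By Lemma~\ref{trans} and compactness, the members of each piece, other than the final point, are equivariantly identified by the flow normal to them. Near $s_*$, rescale and finish as in Subsection~\ref{end}. The result is a path of invariant positively curved metrics on $M$ which ends at a metric of curvature $1$.

The constants $\eps,\tau_0,\kappa,\lambda$, and the value of $r$ at which we pass to Subsection~\ref{end}, can be chosen uniformly on $\mathcal K$. With these fixed, every step depends continuously on $g$ in the $C^\infty$ topology. Indeed, $\Phi_0$ varies continuously in $C^0$, so $\Phi$ varies continuously in $C^\infty$, and the later steps are smooth constructions from $g$ and $\Phi$.

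It remains to check naturality. A different choice of chamber changes the construction only by an element of $W$. The vector $\rho$ and the maps $\Theta^+$, $\Theta^1$ are compatible with all automorphisms of the Coxeter graph. Everything else is determined by the metric. So the same constants work on $\widehat{\mathcal K}$, and the deformation commutes with the normalizer of $\Gamma$.
\end{proof}

Corollary~\ref{linear} follows, because $G$ preserves the round metric $D_1(g)$. If $X$ is as in Theorem~\ref{first}, then $X=M/\Gamma$ with $M$ a closed simply connected manifold, by \cite[Theorem~1.5]{GL}. The group $\Gamma$ is finite, and it contains a reflection because $X$ has boundary. So Theorem~\ref{first} follows as well.

\begin{proof}[Proof of Theorem~\ref{second}]
We may assume that $\cR^+(X)$ is non-empty. Write $X=M/\Gamma$ as above, so that the two spaces of metrics are $\cR^+$ and $\cR^1$. Let $\mathcal D\subset\Diff(M)$ be the centralizer of $\Gamma$.

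We first show that $\mathcal D$ is transitive on $\cR^1$. A metric in $\cR^1$ identifies $M$ with the unit sphere of a representation $E\oplus V$, where $W$ acts trivially on $V$. The fixed points of $\Gamma_C$ in the interior of $C$ form a non-empty convex set. So the isotropy representation $V'$ of $\Gamma_C$ at these points does not depend on the metric. Since $E\oplus V\cong\R\oplus V'$ as representations of $\Gamma_C$, the representation $V$ does not depend on the metric either. This proves transitivity.

Isometries to the unit sphere can locally be chosen to depend continuously on the metric, and nearby orthogonal representations of $\Gamma$ are conjugate by elements near the identity. Hence $\cR^1$ is homeomorphic to $\mathcal D/K$, where $K$ is a compact Lie group. Every $\mathcal D$-equivariant self-map of $\mathcal D/K$ is a homeomorphism, because $K$ is not conjugate to a proper subgroup of itself.

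Now let $\mathcal K\subset\cR^+$ be any compact set meeting $\cR^1$. Then $\cR^1\subset\widehat{\mathcal K}$. By the preceding paragraph, the map $D_1$ of Theorem~\ref{third} restricts to a homeomorphism of $\cR^1$.

Suppose that a sphere in $\cR^1$ is null-homotopic in $\cR^+$. Take $\mathcal K$ to contain the null-homotopy, and apply $D_1$. The image of the sphere under this homeomorphism is null-homotopic in $\cR^1$, and hence so is the sphere itself.

Conversely, let $a$ be a sphere in $\cR^+$ based at $g_0\in\cR^1$. Take $\mathcal K$ to contain it, and put $a'=(D_1|_{\cR^1})^{-1}\circ D_1\circ a$. The homotopy $D_t$ moves both $a$ and $a'$ to $D_1\circ a$, and it moves their common base point along the same path. So $a$ and $a'$ represent the same based class in $\cR^+$.

Thus the inclusion induces isomorphisms on all homotopy groups. The same arguments show that it is bijective on path components. Finally, every metric in $\cR^+$ is joined to the single orbit $\cR^1$, so the moduli space is path connected.
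\end{proof}

\begin{rem}\label{hemi}
For the hemisphere $X=\bS^n_+$, uniqueness of collars shows that $\mathcal D/K$ is weakly equivalent to $\Diff(D^n)/\mathbf O(n)$. The latter is weakly equivalent to the pseudoisotopy space of $S^{n-1}$. By Cerf's theorem \cite{Ce}, the space $\cR^+(\bS^n_+)$ is therefore path connected for $n\geq6$. By \cite{FH,Ig}, for $j\geq1$ and $n$ large compared with $j$, the group $\pi_j\cR^+(\bS^n_+)$ has rank one if $j\equiv3\pmod4$, and rank zero otherwise.
\end{rem}

\begin{thebibliography}{GQTW}

\bibitem[AKLM]{AKLM} D.~Alekseevsky, A.~Kriegl, M.~Losik, and P.~Michor, \emph{Reflection groups on Riemannian manifolds}, Ann. Mat. Pura Appl. \textbf{186} (2007), 25--58.

\bibitem[BaK]{BK} R.~Bamler and B.~Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem[BP]{BP} A.~Berman and R.~Plemmons, \emph{Nonnegative matrices in the mathematical sciences}, SIAM, 1994.

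\bibitem[BeK]{BeKr} R.~Bettiol and A.~Krishnan, \emph{Ricci flow does not preserve positive sectional curvature in dimension four}, Calc. Var. Partial Differential Equations \textbf{62} (2023).

\bibitem[BdR]{BdR} O.~Burlet and G.~de Rham, \emph{Sur certaines applications g\'en\'eriques d'une vari\'et\'e close \`a $3$ dimensions dans le plan}, Enseign. Math. \textbf{20} (1974), 275--292.

\bibitem[Ce]{Ce} J.~Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970), 5--173.

\bibitem[Da]{Da} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton Univ. Press, 2008.

\bibitem[FG]{FG} F.~Fang and K.~Grove, \emph{Reflection groups in non-negative curvature}, J. Differential Geom. \textbf{102} (2016), 179--205.

\bibitem[FGT]{FGT} F.~Fang, K.~Grove, and G.~Thorbergsson, \emph{Tits geometry and positive curvature}, Acta Math. \textbf{218} (2017), 1--53.

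\bibitem[FH]{FH} F.~T. Farrell and W.~C. Hsiang, \emph{On the rational homotopy groups of the diffeomorphism groups of discs, spheres and aspherical manifolds}, Proc. Sympos. Pure Math. \textbf{32}, Part~1 (1978), 325--337.

\bibitem[Ga]{GG} F.~Galaz-Garc\'\i a, \emph{Positive sectional curvature on exotic spheres in infinitely many dimensions}, arXiv:2610.31528.

\bibitem[GQTW]{GQTW} F.~Galaz-Garc\'\i a, C.~Qian, L.~Tadman, and W.~Tuschmann, \emph{Diffeomorphism stability under a lower sectional curvature bound}, arXiv:2612.21152.

\bibitem[GL]{GL} C.~Gorodski and A.~Lytchak, \emph{Isometric actions on spheres with an orbifold quotient}, Math. Ann. \textbf{365} (2016), 1041--1067.

\bibitem[GW]{GW} R.~Greene and H.~Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{12} (1979), 47--84.

\bibitem[Ha]{Ha} R.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

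\bibitem[Ig]{Ig} K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory \textbf{2} (1988), 1--355.

\bibitem[Per]{Per} G.~Perelman, \emph{Elements of Morse theory on Aleksandrov spaces}, St. Petersburg Math. J. \textbf{5} (1994), 205--213.

\bibitem[Pet]{Pet} A.~Petrunin, \emph{Semiconcave functions in Alexandrov's geometry}, Surv. Differ. Geom. \textbf{11} (2007), 137--201.

\bibitem[Wi]{Wi} B.~Wilking, \emph{Positively curved manifolds with symmetry}, Ann. of Math. \textbf{163} (2006), 607--668.

\end{thebibliography}

\end{document}
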